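\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\Err}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Endpoint stability for the IPM equation]{Stability of stratified solutions of the inviscid incompressible porous medium equation at the Lipschitz endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a linear stable stratification is stable for the incompressible porous medium equation, in every dimension, under perturbations which are small in $\dot B^1_{\infty,1}$. This is the largest critical Besov space which controls the Lipschitz norm. No decay or periodicity is required, so all small $C^{1,\alpha}$ perturbations are allowed. Every smooth, uniformly decreasing profile is stable in the same sense if the perturbation is also small in $L^2$. Other Besov norms remain bounded for all time, and we obtain rates of convergence on the whole space and in periodic domains. As a consequence, for $p\ge2$ and $s>d/p$, such a profile is stable in $L^2\cap B^s_{p,q}$ if and only if $B^s_{p,q}\subset W^{1,\infty}$. The proof combines a maximal regularity estimate along particle paths with the conservation of volume between level sets of the density.
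\end{abstract}
\maketitle

\section{Introduction}

In a stably stratified porous medium, gravity damps horizontal variations of the density and leaves vertical variations alone. Elgindi \cite{E} showed that this partial damping gives global solutions near a linear profile, for small data in $H^{20}$. The admissible class has since been enlarged several times, within $L^2$-based spaces. The purpose of this paper is to find where stability ends in the Besov scale.

\subsection{The inviscid IPM equation}
Let $d\ge2$, and let $\D$ be one of $\R^d$, $\T^{d-1}\times\R$, $\T^d$, where $\T=\R/2\pi\mathbb Z$. Functions on $\D$ are regarded as functions on $\R^d$, and $\|\cdot\|_p$ is the norm of $L^p(\D)$. We write $X=(x,y)\in\R^{d-1}\times\R$ for points, $\zeta=(\xi,\eta)$ for frequencies and $u=(v,w)$ for the velocity. The incompressible porous medium (IPM) equation is
\[
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \curl(u+\rho e_d)=0,\qquad \dv u=0 .
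\]
Every density $\Omega(y)$ is stationary. We assume throughout that $a=-\Omega'$ is smooth and bounded with all its derivatives, that $\inf a>0$, and that $a$ is periodic if $\D=\T^d$. With $D_t=\partial_t+u\cdot\nabla$, the perturbation $\theta=\rho-\Omega$ solves
\begin{equation}\label{ipm}
D_t\theta=a(y)w,\qquad u=-\nabla P-\theta e_d,\qquad\dv u=0 .
\end{equation}

\subsection{The function spaces}
Fix a smooth $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\Delta_j=\chi(2^{-j}|D|)-\chi(2^{1-j}|D|)$ and $f_j=\Delta_jf$ for $j\in\mathbb Z$. The space $\B=\dot B^1_{\infty,1}$ consists of the Lipschitz functions with
\[
\|f\|_\B=\sum_j2^j\|f_j\|_\infty<\infty,\qquad \nabla f=\sum_j\nabla f_j .
\]
This seminorm is invariant under the scaling $f\mapsto\lambda^{-1}f(\lambda X)$ of the equation.

Fix $0<\sigma\le\frac12$. Given $1\le p,q\le\infty$ and weights with $W_0=1$ and $2^\sigma\le W_{j+1}/W_j\le2^{1/\sigma}$, we set, for sequences and for functions,
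\[
|c_j|_Y=\|(W_jc_j)\|_{\ell^q},\qquad \|f\|_Y=\big|\,\|f_j\|_p\big|_Y .
\]
We call $Y$ \emph{admissible} if $p\ge2$ or if $a$ is constant. The main example is $\dot B^s_{p,q}$ with $\sigma\le s\le1/\sigma$, for which $W_j=2^{js}$.

For $T\ge1$, let $\Delta^T_j$ be defined like $\Delta_j$ with $|\zeta|$ replaced by $(T|\xi|^2+\eta^2)^{1/2}$. Let $Y_T$ be the corresponding seminorm, in which each horizontal derivative carries a factor $\sqrt T$. For $T'\le T$ we have $\Delta_j^{T'}=\sum_{i\ge j-2}\Delta^{T'}_j\Delta_i^T$, and so
\begin{equation}\label{mono}
\|f\|_Y\lesssim\|f\|_{Y_{T'}}\lesssim\|f\|_{Y_T}.
\end{equation}
Constants depend only on $d$, $a$ and $\sigma$ unless we indicate otherwise.

\subsection{Stability of the steady states}
A solution is a continuous pair $(\theta,u)$ which satisfies \eqref{ipm} and is bounded in $\B$ on bounded time intervals. Darcy's law determines $u$ only up to a function of time. This reflects the symmetry
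\begin{equation}\label{frame}
(\rho,u)\mapsto\big(\rho(t,X+Z(t)),\,u(t,X+Z(t))-\dot Z(t)\big).
\end{equation}
If $\theta_0\in L^2$, we require as usual that $\theta,u\in L^\infty_{\rm loc}([0,\infty);L^2)$, and that $u$ have mean zero if $\D=\T^d$. Otherwise we require $u(t,0)=0$. Put
\[
E=0\ \text{ if $a$ is constant},\qquad E=\|\theta_0\|_2\ \text{ if it is not.}
\]

\begin{thm}[Main result]\label{main}
There is $\epsilon_0=\epsilon_0(d,a,\sigma)>0$ with the following property. If $\theta_0\in\B$ and $\epsilon:=\|\theta_0\|_\B+E\le\epsilon_0$, then \eqref{ipm} has a unique global solution. For every admissible $Y$ and every $t\ge0$, with $T=1+t$,
\begin{equation}\label{mainest}
\|\theta(t)\|_{Y_T}+T^{1/2}\|v(t)\|_{Y_T}+T\|w(t)\|_{Y_T}\lesssim\|\theta_0\|_Y+E .
\end{equation}
\end{thm}

The norm $\|\theta_0\|_Y$ need not be small. The choice $Y=\B$ gives
\[
\|\partial_y\theta\|_\infty+T^{1/2}\|(\nabla_x\theta,\partial_yv)\|_\infty+T\|(\nabla_xv,\partial_yw)\|_\infty+T^{3/2}\|\nabla_xw\|_\infty\lesssim\epsilon .
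\]

\begin{thm}[Long-time behavior]\label{asym}
In Theorem \ref{main}, let $Y=\dot B^s_{p,q}$ be admissible.
\begin{enumerate}
\item Let $\D=\R^d$. If $p\le r\le\infty$ and $s'=s-d(\frac1p-\frac1r)>0$, then
\[
\|(\theta,T^{1/2}v,Tw)(t)\|_{\dot B^{s'}_{r,q}}\le C_{s'}\,T^{-\frac{d-1}2(\frac1p-\frac1r)}(\|\theta_0\|_Y+E).
\]
If $\theta_0\in L^2$, then $\|\theta(t)\|_\infty+\|\theta(t)\|_\B\to0$.
\item Let $\D\ne\R^d$, and use a frame \eqref{frame} in which $w$ has horizontal mean zero. Then $\rho(t)-\rho^*\to0$ in $W^{1,\infty}$, where $\rho^*(y)$ is the measure-preserving stratification of $\rho_0$, and
\[
\|\rho(t)-\rho^*\|_p\lesssim T^{-s/2}(\|\theta_0\|_Y+E).
\]
\end{enumerate}
\end{thm}

Recall that $B^s_{p,q}\subset W^{1,\infty}$ exactly when $s>1+d/p$, or $s=1+d/p$ and $q=1$. All these spaces are contained in $\B$. In the remaining spaces the picture is different.

\begin{thm}[Sharpness]\label{sharp}
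Suppose that $B^s_{p,q}\not\subset W^{1,\infty}$. Then there are $\theta_0\in C_c^\infty(\D)$, arbitrarily small in $L^2\cap B^s_{p,q}$, whose smooth solution either blows up in finite time or is unbounded in $C^\alpha$ for every $\alpha\in(0,1)$.
\end{thm}

Say that $\Omega$ is stable in a space $\mathcal Z$ if all $H^\infty$ data which are small in $\mathcal Z$ give global smooth solutions with $\sup_t\|\theta(t)\|_{\mathcal Z}\le C\|\theta_0\|_{\mathcal Z}$. Theorems \ref{main} and \ref{sharp}, with the energy estimate \eqref{energy} below, give the following.

\begin{cor}
Let $2\le p\le\infty$, $1\le q\le\infty$ and $s>d/p$. Then $\Omega$ is stable in $L^2\cap B^s_{p,q}(\D)$ if and only if $B^s_{p,q}\subset W^{1,\infty}$.
\end{cor}

\begin{rema}
We do not treat domains with boundary or profiles with $\inf a=0$. For nonconstant $a$ we have not removed the hypothesis $\theta_0\in L^2$.
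\end{rema}

\subsection{Comparison with other results}
All the results quoted here are two-dimensional. For the linear profile, Elgindi \cite{E} proved stability in $W^{4,1}\cap H^{20}(\R^2)$ and in $H^{20}(\T^2)$. (Gravity has the opposite sign there.) On $\R^2$ the regularity was lowered by Bianchini, Crin-Barat and Paicu \cite{BCP} to $s>3$, and Jo and Kim \cite{JK} treated nearly linear profiles in $H^4$.

The closest works are two recent ones, both for the linear profile on $\R^2$. Bianchini, Crin-Barat, Shou and Wang \cite{BCSW} prove stability for data in $\dot B^1_{2,1}\cap\dot B^2_{2,1}$ which are small in $\dot B^2_{2,1}$, and deduce stability in $H^s$ for $s>2$. Li and Li \cite{LL} obtain stability in $H^s$, $s>2$, independently, together with convergence in $H^s$.

General uniformly decreasing profiles were treated on $\T\times\R$ by Bianchini, Jo, Park and Wang \cite{BJPW}, in $H^s$ with $s>2$ and with the rate $t^{-s/2}$. For the periodic channel see \cite{CCL,P,BMN}. In the other direction, Kiselev and Yao \cite{KY} proved instability below $H^2$. The problem is ill-posed in $H^2$ \cite{BCM} and mildly ill-posed in $W^{1,\infty}$ \cite{XY}.

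Theorem \ref{main} replaces $\dot B^2_{2,1}$ by the last space in the chain
\[
\dot B^{1+d/2}_{2,1}\subset\dot B^{1+d/p}_{p,1}\subset\dot B^1_{\infty,1}\qquad(2\le p\le\infty),
\]
and for the linear profile it needs no other hypothesis. It also covers all dimensions, and general profiles on the whole space. For $(d,p,r)=(2,1,2)$, Theorem \ref{asym} gives the exponents $\frac14,\frac34,\frac54$ of \cite{E}. For $p=2$ on $\T\times\R$ it gives the rate of \cite{BJPW}. Theorem \ref{sharp} is a simple adaptation of the bubble argument of \cite{KY}.

\subsection{The ideas behind the proofs}
Most earlier proofs bound $\int_0^\infty\|\nabla w\|_\infty dt$; the exception is the weighted $H^s$ energy of \cite{LL}. Our bound $\|\nabla w\|_\infty\lesssim\epsilon/t$ is not integrable. Each interval $[T,2T]$ may therefore contribute an error of size $\epsilon^2$, and these errors cannot be summed.

Instead we compare the solution at time $T$ directly with the datum. After dividing $t$ by $T$ and $x$ by $\sqrt T$, we use three facts. First, the part of $\theta$ with $|\eta|\ll|\xi|$ is a small multiple of $w$. Second, the rest of $\theta$ is controlled by its value at an earlier time $T/\Lambda$. At that time it describes horizontal averages over distances much longer than the fluid layers have slid past each other. Such averages are almost conserved, because the volume between two level sets of $\rho$ is conserved. Third, $w$ is controlled by $\theta$. This is a maximal regularity estimate, and to avoid a logarithmic loss we prove it in norms which are H\"older continuous in time along particle paths.

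Level sets of the density were used for IPM in \cite{P,BJPW}, and as coordinates in \cite{BCSW,LL}. The treatment of the Duhamel integral is the classical one for analytic semigroups \cite[Section 4.3]{Lu}.

\subsection{Organization of the paper}
Section 2 contains the linear estimate and three basic lemmas. Theorem \ref{main} is proved in Section 3, Theorem \ref{asym} in Section 4, and Theorem \ref{sharp} in the Appendix.

\section{The linearized equation at large times}

Until Section \ref{rough} we work with solutions in $H^\infty(\D)$. By the usual energy method they exist locally, and they continue as long as $\nabla\theta$ and $\nabla u$ are bounded. We fix an admissible $Y$ with $\|\theta_0\|_Y<\infty$. The $Y$ norms below are then finite. For $p\ge2$ this is clear. For $p<2$ the coefficient $a$ is constant, and it follows from Duhamel's formula, since a product of two $H^\infty$ functions lies in every $W^{k,1}$.

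For $T\ge1$ put $\mu=1/T$ and
\[
(\theta^T,v^T,w^T)(t,x,y)=(\theta,\sqrt T\,v,Tw)(Tt,\sqrt T\,x,y).
\]
We keep the original measure in all $L^p$ norms, so that $Y_T$ becomes $Y$. Dropping the superscript, the rescaled system is
\begin{equation}\label{resc}
D_t\theta=aw,\qquad v=-\nabla_xP,\qquad \mu w=-\partial_yP-\theta,\qquad\dv u=0.
\end{equation}
Hence
\begin{equation}\label{symb}
w=-L\theta,\qquad L=\frac{|\xi|^2}{\mu|\xi|^2+\eta^2},\qquad \hat v=\frac{\xi\eta}{(1+\mu)|\xi|^2+\eta^2}\,(\hat\theta-\hat w).
\end{equation}
The last symbol is smooth on the unit sphere uniformly in $\mu$, whereas $L$ is not uniformly bounded. All statements in this section are uniform in $\mu\in(0,1]$.

\subsection{The resolvent}
Let $a_0(y)$ be a smooth function with values in $[\inf a,\sup a]$. Then $a_0L$ is bounded, self-adjoint and nonnegative on $L^2(\R^d,dX/a_0)$. Put
\[
\Sigma=\{|\lambda|\ge1,\ |\arg\lambda|\le3\pi/4\},\qquad \omega_b(X)=b\,(1+|x|+b|y|)^{-d-3}.
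\]

\begin{lemm}\label{resolvent}
Fix a Schwartz function $\varphi$ with spectrum in $\{\frac18\le|\xi|\le2\}$. For $\lambda\in\Sigma$ let $b=(\mu+|\lambda|^{-1})^{1/2}$ and $K=L(\lambda+a_0L)^{-1}\varphi$. Then for $0\le n\le2$,
\[
|\nabla_x^nK|\lesssim\omega_b,\qquad|\nabla^n_x\partial_yK|\lesssim b\,\omega_b,\qquad|\partial_y^2K|\lesssim b^2(\omega_b+\omega_1).
\]
The constants do not depend on the derivatives of $a_0$.
\end{lemm}

\begin{proof}
After a Fourier transform in $x$,
\begin{equation}\label{ode}
-\partial_y^2\hat K+Q\hat K=\lambda^{-1}|\xi|^2\hat\varphi,\qquad Q=|\xi|^2(\mu+a_0/\lambda).
\end{equation}
For $\nu=e^{i\arg\lambda/2}$ we have $\operatorname{Re}\nu\gtrsim1$, $\operatorname{Re}(\nu Q)\gtrsim b^2$ and $|Q|\lesssim b^2$. So in the variable $by$ the operator $\nu b^{-2}(-\partial_y^2+Q)$ is uniformly coercive on $H^1(\R)$. It remains so after conjugation by $e^{cb|y-y'|}$ for small $c>0$. Since $H^1(\R)\subset L^\infty$, the Lax--Milgram lemma gives the first of the following bounds for the Green function of $-\partial_y^2+Q$:
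\[
|G(y,y')|\lesssim b^{-1}e^{-cb|y-y'|},\qquad|\partial_yG(y,y')|\lesssim e^{-cb|y-y'|}.
\]
The second follows by integrating $\partial_y^2G=QG$ from $\pm\infty$. The argument also applies when $|\xi|^2$ ranges over a fixed complex neighborhood of $[\frac1{64},4]$, so the $\xi$-derivatives of $G$ obey the same bounds. Since $|\lambda|^{-1}\le b^2\le2$, inverting the Fourier transform gives the first two estimates. The third follows from \eqref{ode}.
\end{proof}

\subsection{Three basic lemmas}
Let $m$ be smooth and homogeneous of degree zero, and write $m_j=m(D)\Delta_j$. The first lemma is standard; compare \cite[Section 2.10]{BCD}.

\begin{lemm}\label{comm}
We have
\begin{equation}\label{c1}
\|[U\cdot\nabla,m_j]f\|_p\le C_m\sum_{i\ge j-3}\big(\|\nabla U\|_\infty\|f_i\|_p+\|\nabla f\|_\infty\|U_i\|_p\big),
\end{equation}
and, for $p\ge2$ and every $\ve>0$,
\begin{equation}\label{c2}
\big|\,\|[m_j,a]f\|_p\big|_Y\le\ve\big|\,\|f_j\|_p\big|_Y+C_{m,\ve}\|f\|_2 .
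\end{equation}
In \eqref{c2} one may replace $L^p$ and $L^2$ by $L^2_tL^p$ and $L^2_tL^2$.
\end{lemm}

\begin{proof}
Split off $\sum_{i\ge j-3}U_i$, and for this part estimate the two terms of the commutator separately. The rest of $U$ has frequency at most $2^{j-3}$. It interacts only with the $f_i$ with $|i-j|\le2$, and we apply the mean value theorem to it under the kernel of $m_j$. This proves \eqref{c1}.

For $j\ge0$ and any $n$, the same splitting gives
\[
\|[m_j,a]f\|_p\le C_m2^{-j}\sum_{|i-j|\le2}\|f_i\|_p+C_{m,n}2^{-nj}\|f\|_p.
\]
Use this for large $j$, and the bound $C_m\|f\|_p$ for the other $j$. Finally use Bernstein's inequality $\|f\|_p\le C_J\|f\|_2+\sum_{i>J}\|f_i\|_p$ with $J$ large. It is uniform in $\mu$, since a rescaled frequency ball lies in the original ball of the same radius.
\end{proof}

We will use without comment that $|\sum_{i\ge j-5}c_i|_Y\lesssim|c_j|_Y$.

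Let $I$ be a time interval of length at most $1$, and let $\Phi_t$ be the flow of $u$. Define
\[
\|f\|_{\A_p(I)}=\|f(t,\Phi_t(\cdot))\|_{C^{1/2}(I;L^p)},\qquad \|f\|_{Y(I)}=\big|\,\|f_j\|_{\A_p(I)}\big|_Y .
\]
Clearly $\|fg\|_{\A_p}\le\|f\|_{\A_\infty}\|g\|_{\A_p}$. For two labels $\alpha,\beta$ put $X_t=\Phi_t\beta-\Phi_t\alpha$.

\begin{lemm}\label{lagr}
Assume that $\|\nabla u\|_\infty\le1$ on $I$. Let $k(\alpha,X)$ and $A(t,\alpha,\beta)$ be invariant under simultaneous translation of the labels by periods of $\D$, and suppose that
\begin{gather}
\int_{\R^d}\sup_\alpha|k|\,dX\le1,\qquad\int_{\R^d}|X|\sup_\alpha(|k|+|\nabla_Xk|)\,dX\le b^{-1},\label{kcond}\\
|A|\le1,\qquad|A(t)-A(t')|\le|t-t'|^{1/2}+|t-t'||X_{t'}|.\label{Acond}
\end{gather}
Then $J(t,\alpha)=\int_{\R^d}k(\alpha,X_t)A(t,\alpha,\beta)f(t,\Phi_t\beta)\,d\beta$ satisfies
\[
\|J(t)\|_p\le\|f\|_{\A_p},\qquad\|J(t)-J(t')\|_p\lesssim\big(|t-t'|^{1/2}+b^{-1}|t-t'|\big)\|f\|_{\A_p}.
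\]
In particular, for $\psi\in C_c^\infty$ the operators $\psi(2^{-j}D)$ are bounded on $\A_p$ uniformly in $j$.
\end{lemm}

\begin{proof}
The maps $\alpha\mapsto X_t$ and $\beta\mapsto X_t$ preserve measure. By Schur's test, a kernel bounded by $g(X_t)$ has norm at most $\|g\|_{L^1(\R^d)}$ on $L^p$. This gives the first bound. For the second, change $t$ to $t'$ in $k$, then in $A$, then in $f$, and note that
\[
|k(\alpha,X_t)-k(\alpha,X_{t'})|\le\Big|\int_{t'}^t|X_s||\nabla k(\alpha,X_s)|\,ds\Big|.
\]
For the last assertion take $A=1$ and dilate to $j=0$, which preserves $\|\nabla u\|_\infty$.
\end{proof}

The third lemma concerns the level sets of $\rho$ at a fixed time. Define $h(x,z)$ by
\begin{equation}\label{hdef}
\rho(x,z+h(x,z))=\Omega(z).
\end{equation}

\begin{lemm}\label{iso}
Suppose that $\gamma=\|\nabla\theta\|_\infty+\|a'\|_\infty\|\theta\|_\infty$ is small. If $a$ is not constant, suppose also that $\|\theta\|_2\lesssim E$. Then $\|\nabla h\|_\infty\lesssim\gamma$, $\|\nabla_xh\|_\infty\lesssim\|\nabla_x\theta\|_\infty$, and for $f\in H^\infty$,
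\begin{gather}
\|h\|_Y\lesssim\|\theta\|_Y+E,\qquad\|f(x,z+h)\|_Y\lesssim\|f\|_Y+\|\nabla f\|_\infty(\|\theta\|_Y+E),\label{iso1}\\
\|m(D)\theta\|_Y\le C\|m(D)h\|_Y+C_m(\gamma+\ve)\|\theta\|_Y+C_{m,\ve}E.\label{iso2}
\end{gather}
\end{lemm}

\begin{proof}
Let $\vartheta=y-\Omega^{-1}(\rho)$. Then $|\vartheta|\approx|\theta|$, $|\nabla_x\vartheta|\approx|\nabla_x\theta|$ and $\|\nabla\vartheta\|_\infty\lesssim\gamma$. For $0\le r\le1$ define $h^r$, $g^r$ and $f^r$ by
\[
h^r=\vartheta(x,y+rh^r),\qquad g^r=\Omega(y-(1-r)h^r)-\Omega(y),\qquad f^r=f(x,y+rh^r).
\]
Thus $h^1=h$, $g^0=\theta$ and $g^1=0$. Differentiation gives the gradient bounds for $h$, and also $\|\nabla h^r\|_\infty+\|\nabla g^r\|_\infty\lesssim\gamma$. With $D_r=\partial_r-h^r\partial_y$ we have
\[
D_rh^r=0,\qquad D_rg^r=-ah^r,\qquad D_rf^r=0.
\]
The characteristics are $\Psi_r(x,y)=(x,y-r\vartheta)$, with Jacobian in $[\frac12,2]$. Put
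\[
c_j=\int_0^1\big(\|[h^r\partial_y,m_j]h^r\|_p+\|[h^r\partial_y,m_j]g^r\|_p+\|[m_j,a]h^r\|_p\big)\,dr .
\]
Apply $m_j$ and integrate from $r$ to $1$. Up to errors $O(c_j)$ in $L^p$,
\[
(m_jh^r)\circ\Psi_r=(m_jh)\circ\Psi_1,\qquad (m_jg^r)\circ\Psi_r=\Big(\int_r^1a\circ\Psi_{r'}\,dr'\Big)(m_jh)\circ\Psi_1 .
\]
At $r=0$ the last integral lies in $[\inf a,\sup a]$. Therefore
\[
\|m_j\theta\|_p\lesssim\|m_jh\|_p+c_j,\qquad\|m_jh^r\|_p+\|m_jg^r\|_p\lesssim\|m_j\theta\|_p+c_j .
\]
Since $\|h^r\|_2\lesssim\|\theta\|_2$, Lemma \ref{comm} gives
\[
|c_j|_Y\le C_m(\gamma+\ve)\sup_r(\|h^r\|_Y+\|g^r\|_Y)+C_{m,\ve}E.
\]
Taking $m=1$ and absorbing, we find that the supremum is $\lesssim\|\theta\|_Y+E$. Then \eqref{iso2} follows for general $m$. The estimate for $f^1$ follows in the same way from $D_rf^r=0$ and \eqref{c1}.
\end{proof}

\section{The proof of Theorem \ref{main}}

For the a priori estimates we shift time so that the datum is given at $t=1$. For a smooth solution on $[1,t^*]$ define
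\[
N(T)=\|\theta^T\|_{Y([1/2,1])}+\|w^T\|_{Y([1/2,1])},\qquad N=\sup_{2\le T\le t^*}N(T).
\]
Let $M$ denote $N$ in the case $Y=\B$. We shall choose, in this order, a small $\kappa\le\frac14$, a large power of two $\Lambda\ge4$, and a small $\ve$. In Sections 3.1--3.3 we assume that $M+E$ is small in terms of all three. We write $\Err$ for any quantity bounded by
\[
C_{\kappa,\Lambda}(M+E+\ve)N+C_{\kappa,\Lambda,\ve}E .
\]

\subsection{Energy estimates}
By \eqref{mono} and \eqref{symb}, in the original variables,
\begin{equation}\label{point}
\begin{gathered}
\|\theta\|_Y+t^{1/2}\|v\|_Y\lesssim N,\\
\|\nabla\theta\|_\infty+t^{1/2}\|(\nabla_x\theta,\nabla u)\|_\infty+t\|\nabla_xv\|_\infty\lesssim M.
\end{gathered}
\end{equation}
Let $z=\Omega^{-1}(\rho)$ and $F=\int_z^y(\Omega(z)-\Omega(y'))\,dy'$. Then $F\approx\theta^2$ and $D_tF=\theta w$, while $\int\theta w=-\|u\|_2^2$. Hence, with no smallness assumption,
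\begin{equation}\label{energy}
\|\theta(t)\|_2^2+\int_1^t\|u\|_2^2\lesssim\|\theta_0\|_2^2 .
\end{equation}
As in \cite{P}, we differentiate once more:
\[
\frac d{dt}\|u\|_2^2=-2\int(a-\partial_y\theta)w^2+2\int w\,v\cdot\nabla_x\theta\le-c\|w\|_2^2+\frac Ct\|u\|_2^2 .
\]
Multiplying by $t$ and using \eqref{energy}, we get
\begin{equation}\label{energy2}
\int_1^{t^*}t\|w\|_2^2\,dt\lesssim\|\theta_0\|_2^2 .
\end{equation}

Now let $\Lambda\le T\le t^*$, and let $I=[1/\Lambda,1]$. Cover $[T/\Lambda,T]$ by the intervals $[T'/2,T']$ with $T'=2^{-n}T$. Each $\Delta_j^T$ meets only the $\Delta_i^{T'}$ with $|i-j|\le C_\Lambda$. So \eqref{symb} gives first $\|\nabla u^T\|_\infty\le C_\Lambda M\le1$ on $I$. Then Lemma \ref{lagr} and \eqref{energy2} give
\begin{equation}\label{window}
\begin{gathered}
\|(\theta^T,u^T)\|_{Y(I)}\le C_\Lambda N,\qquad\|(\theta^T,u^T)\|_{\B(I)}\le C_\Lambda M,\\
\|w^T\|_{L^2(I;L^2)}\le C_\Lambda\|\theta_0\|_2 .
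\end{gathered}
\end{equation}
On $[\frac14,1]$ the same bounds hold with constants independent of $\Lambda$. In the rescaled variables we have
\begin{equation}\label{block}
D_t(m_j\theta)=a\,m_jw+r_j,\qquad r_j=[m_j,a]w+[u\cdot\nabla,m_j]\theta .
\end{equation}
If $m$ depends only on $\kappa$, then Lemma \ref{comm} and \eqref{window} give
\begin{equation}\label{rem}
\big|\,\|r_j\|_{L^2(I;L^p)}\big|_Y\le\Err .
\end{equation}

\subsection{Decay of the vertical velocity}

\begin{prop}\label{maxreg}
Let $\Lambda\le T\le t^*$ and $\Theta=\big|\sup_{1/4\le t\le1}\|\theta^T_j(t)\|_p\big|_Y$. Then
\[
N(T)\le C\Theta+\Err,
\]
where $C$ does not depend on $\kappa$, $\Lambda$ or $\ve$.
\end{prop}

\begin{proof}
We use the rescaled variables on $I=[t_0,1]$, where $t_0=\frac14$. Put
\[
\delta=\|(\theta,u)\|_{\B(I)}+\|a'\|_\infty\|w\|_{L^2(I;L^\infty)}.
\]
Since $\|w\|_\infty\lesssim\|w\|_\B+\|w\|_2$, we have $\delta\lesssim M+E$. Let $\tilde w_j=(1-\chi(2^{3-j}|D_x|))w_j$. We claim that
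\begin{equation}\label{claim}
\|\tilde w_j\|_{\A_p([1/2,1])}\lesssim\sum_{i\ge j-5}\|\theta_i(t_0)\|_p+\delta n_j,\qquad n_j=\sum_{i\ge j-5}\|(\theta_i,u_i)\|_{\A_p(I)}.
\end{equation}

The claim implies the proposition. Indeed, $|\eta|\gtrsim2^j$ on the spectrum of $w_j-\tilde w_j$, and $L$ is uniformly smooth there. So $w_j-\tilde w_j$ is bounded by $\theta_j$, both in $L^p$ and in $\A_p$. The $L^p$ bound and \eqref{claim} give $|\sup_{[1/2,1]}\|w_j\|_p|_Y\le C\Theta+\Err$. Then \eqref{block} and \eqref{rem} with $m=1$ give the same bound for $\|\theta\|_{Y([1/2,1])}$. Finally the $\A_p$ bound and \eqref{claim} give it for $\|w\|_{Y([1/2,1])}$.

To prove \eqref{claim} we may take $j=0$. The dilation $(\theta,u)\mapsto2^j(\theta,u)(t,2^{-j}X)$, $a\mapsto a(2^{-j}y)$ preserves \eqref{resc} and $\delta$, and we will use $a$ only through $\inf a$, $\sup a$ and $\delta$.

\emph{Step 1: The frame of a particle.}
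For a label $\alpha$ put
\[
f^\sharp(t,X)=f(t,\Phi_t\alpha+X),\qquad a_0=a^\sharp(t_0),\qquad e=a^\sharp-a_0.
\]
The functions $a_0$ and $e$ do not depend on $x$, and
\[
\partial_t\theta^\sharp+a_0L\theta^\sharp=\mathcal F,\qquad\mathcal F=e\,w^\sharp-\big(u^\sharp-u^\sharp(t,0)\big)\cdot\nabla\theta^\sharp .
\]
We have $\tilde w_0(t,\Phi_t\alpha)=\int\varphi\,w^\sharp\,dX$ for a fixed $\varphi$ as in Lemma \ref{resolvent}. Let $K_\tau=Le^{-\tau a_0L}\varphi$, so that $K_0=L\varphi$ and $\partial_\tau K_\tau=-L(a_0K_\tau)$. Testing the equation at time $s$ against $K_{t-s}$ gives
\begin{equation}\label{duh}
-\tilde w_0(t,\Phi_t\alpha)=\int K_{t-t_0}\theta^\sharp(t_0)\,dX+S(t),
\end{equation}
where
\[
S(t)=\int_{t_0}^tB_{t-s}(s)\,ds,\qquad B_\tau(s)=\int K_\tau\mathcal F(s)\,dX.
\]
Let $K^\lambda$ be the kernel of Lemma \ref{resolvent}, and let $\Gamma_\tau$ be the boundary of $\tau^{-1}\Sigma$, for $0<\tau\le1$. Then
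\begin{equation}\label{contour}
\partial_\tau^nK_\tau=\frac1{2\pi i}\int_{\Gamma_\tau}\lambda^ne^{\lambda\tau}K^\lambda\,d\lambda,\qquad n=-1,0,1,
\end{equation}
where $\partial_\tau^{-1}$ means $\int_0^\tau$. All these kernels have spectrum in $\{|\xi|\ge\frac18\}$.

Write $f^+=\sum_{i\ge-5}f_i$, so that $f-f^+$ has spectrum in $\{|\zeta|\le\frac1{32}\}$. In the first term of \eqref{duh} we may replace $\theta$ by $\theta^+$. By Lemma \ref{resolvent} and \eqref{contour}, its norm in $C^1([\frac12,1];L^p)$ is $\lesssim\|\theta^+(t_0)\|_p$. It remains to estimate $S$.

\emph{Step 2: The nonlinear term.}
Fix $\lambda\in\Sigma$ and $K=K^\lambda$, and omit the symbol $\sharp$. Let $U=u-u^+$ and $\tilde U(X)=U(X)-U(0)$. By the location of the spectra,
\[
\int K\mathcal F=\int K\big(e\,w^+-u^+\cdot\nabla\theta+u^+(0)\cdot\nabla\theta^+-\tilde U\cdot\nabla\theta^+\big).
\]
The last term needs care, since $\tilde U$ may be as large as $\delta/b$ where $K$ lives. We insert Darcy's law $\theta^+=-\partial_yP^+-\mu w^+$ in it and integrate by parts, using $\dv U=0$:
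\begin{align*}
\int K\mathcal F={}&\int K\,e\,w^+-\int K\,u^+\cdot\nabla\theta-\int\big(u^+(0)\cdot\nabla K\big)\theta^+\\
&-\int K\,\partial_yU\cdot\nabla P^+-\int\partial_yK\,\tilde U\cdot\nabla P^+-\mu\int(\tilde U\cdot\nabla K)\,w^+ .
\end{align*}
Here $\nabla P^+=-(v^+,\theta^++\mu w^+)$ and $\tilde U=X\cdot\int_0^1\nabla U(rX)\,dr$. After the change of variables $X=X_t$, the six terms have the form treated in Lemma \ref{lagr}, with the following choices, understood componentwise:
\[
\begin{array}{c|cccccc}
k&K&K&\nabla K&K&X\partial_yK&\mu X\otimes\nabla K\\[2pt]
A&e&1&u^+(0)&\partial_yU(X_t)&\int_0^1\nabla U(rX_t)dr&\int_0^1\nabla U(rX_t)dr\\[2pt]
f&w^+&u^+\cdot\nabla\theta&\theta^+&\nabla P^+&\nabla P^+&w^+
\end{array}
\]

Each $k$ satisfies \eqref{kcond} up to a constant. This follows from Lemma \ref{resolvent}, from $\mu\le b^2$, and from $\int|X|^n\omega_b\lesssim b^{-n}$ for $n\le2$. In the second column $\|f\|_{\A_p}\lesssim\delta n_0$, and in the others $\|f\|_{\A_p}\lesssim n_0$.

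In those other columns $A$ satisfies \eqref{Acond} up to a factor $C\delta$. For $e$, the reason is that the height of any particle changes by at most $|t-t'|^{1/2}\|w\|_{L^2L^\infty}$. For $u^+(0)$ it is that $\|u^+\|_{\A_\infty}\lesssim\delta$. For the last three, we have $\|\nabla U\|_{\A_\infty}+\|\nabla^2U\|_\infty\lesssim\delta$. Moreover the particle which is at $\Phi_{t'}\alpha+rX_{t'}$ at time $t'$ lies within $C|t-t'||X_{t'}|$ of $\Phi_t\alpha+rX_t$ at time $t$.

Since $b^{-1}\le|\lambda|^{1/2}$, Lemma \ref{lagr} gives
\begin{gather*}
\Big\|\int K^\lambda\mathcal F(t)\Big\|_p\lesssim\delta n_0,\\
\Big\|\int K^\lambda(\mathcal F(t)-\mathcal F(t'))\Big\|_p\lesssim\delta n_0|t-t'|^{1/2}\big(1+|\lambda||t-t'|\big)^{1/2}.
\end{gather*}
Insert this in \eqref{contour}. If $\mathcal G$ is any of $\int_0^\tau B_{\tau'}d\tau'$, $\tau B_\tau$ and $\tau^2\partial_\tau B_\tau$, then
\begin{equation}\label{G}
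\|\mathcal G(t)\|_p\lesssim\delta n_0,\qquad\|\mathcal G(t)-\mathcal G(t')\|_p\lesssim\delta n_0|t-t'|^{1/2}\quad\text{for }|t-t'|\le\tau .
\end{equation}

\emph{Step 3: The time integral.}
We have
\[
S(t)=\int_{t_0}^t\big(B_{t-s}(s)-B_{t-s}(t)\big)ds+\int_0^{t-t_0}B_\tau(t)\,d\tau,
\]
so $\|S(t)\|_p\lesssim\delta n_0$. For $\frac12\le t'<t=t'+\ell\le1$,
\begin{align*}
S(t)-S(t')={}&\int_{t'}^t\big(B_{t-s}(s)-B_{t-s}(t)\big)ds+\int_0^\ell\big(B_\tau(t)-B_\tau(t')\big)d\tau\\
&+\int_{t_0}^{t'}\!\!\int_{t'-s}^{t-s}\big(\partial_\tau B_\tau(s)-\partial_\tau B_\tau(t')\big)d\tau\,ds+\int_{t'-t_0}^{t-t_0}B_\tau(t')\,d\tau .
\end{align*}
By \eqref{G}, the first two terms are $O(\delta n_0\ell^{1/2})$ in $L^p$. So is the third, because
\[
\int_0^\infty r^{1/2}\frac{\ell}{r(r+\ell)}\,dr=\pi\ell^{1/2}.
\]
The fourth is $O(\delta n_0\ell)$, because $t'-t_0\ge\frac14$. This proves \eqref{claim}.
\end{proof}

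\subsection{The weakly damped modes}
In the rescaled variables, let $\Pi$ be the multiplier with symbol $1-\chi\big(|\eta|/(\kappa|\xi|)\big)$. It is smooth and homogeneous of degree zero, and it is supported in $\{|\eta|\ge\kappa|\xi|\}$.

\begin{prop}\label{cons}
For $\Lambda\le T\le t^*$,
\[
\|\Pi\theta^T(1/\Lambda)\|_Y\le C_\kappa\big(\|\theta_0\|_Y+\Lambda^{-1/2}N\big)+\Err .
\]
\end{prop}

\begin{proof}
We work in the original variables on $[1,t_1]$, where $t_1=T/\Lambda$. Let $h$ be given by \eqref{hdef}, and put
\[
H=1+\partial_zh\in[\tfrac12,2],\qquad V=v(t,x,z+h).
\]
The level sets move with the fluid, so $\partial_th+V\cdot\nabla_xh=w(t,x,z+h)$. Differentiating in $z$ and using $\dv u=0$, we obtain the conservation law
\begin{equation}\label{vol}
\partial_tH+\dv_x(HV)=0 .
\end{equation}
By \eqref{point} and Lemma \ref{iso},
\[
t\|\nabla_xV\|_\infty+t^{1/2}\|\partial_zV\|_\infty\lesssim M,\qquad\|h\|_Y+t^{1/2}\|V\|_Y\lesssim N+E .
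\]

Let $\Delta_i^z$ be the dyadic blocks in $z$ alone. As in \eqref{mono}, $|\,\|\Delta_i^zf\|_p|_Y\lesssim\|f\|_Y$. The function $H^{(i)}=\Delta_i^z\partial_zh$ solves
\[
\partial_tH^{(i)}+\dv_x(VH^{(i)})=-\dv_xR_i,\qquad R_i=\Delta_i^zV+[\Delta_i^z,V\partial_z]h .
\]
The one-dimensional case of \eqref{c1}, applied for each $x$, gives
\begin{equation}\label{flux}
\big|\,\|R_i(t)\|_p\big|_Y\lesssim t^{-1/2}(N+E).
\end{equation}

Let $\psi\in C_c^\infty(\D)$ with $\|\psi\|_{p'}\le1$, and solve
\[
\partial_tg+V\cdot\nabla_xg=0,\qquad g(t_1)=\Delta_j^T\psi.
\]
By \eqref{vol}, the flow of $V$ transports the measure $H\,dx\,dz$, which is comparable to Lebesgue measure at all times. Along this flow $|\nabla_xg|$ changes by at most a factor $(t_1/t)^{CM}$. Hence
\[
\|g(t)\|_{p'}\lesssim1,\qquad\|\nabla_xg(t)\|_{p'}\lesssim(t_1/t)^{1/4}\,2^jT^{-1/2}.
\]
Since $\frac d{dt}\int H^{(i)}g=\int R_i\cdot\nabla_xg$, it follows that
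\begin{equation}\label{dual}
2^{-i}\|\Delta_j^TH^{(i)}(t_1)\|_p\lesssim\|\Delta_i^zh(1)\|_p+2^{j-i}T^{-1/2}\int_1^{t_1}(t_1/t)^{1/4}\|R_i(t)\|_p\,dt .
\end{equation}

On the spectrum of $\Pi\Delta_j$ we have $\kappa2^j\lesssim|\eta|\lesssim2^j$. So, in the rescaled variables, $\|\Pi h_j\|_p$ is at most $C_\kappa$ times the sum of the left sides of \eqref{dual} over $|i-j|\le C_\kappa$. Now use \eqref{flux}, \eqref{iso1} at time $1$, and
\[
T^{-1/2}\int_1^{t_1}(t_1/t)^{1/4}t^{-1/2}dt\le4\Lambda^{-1/2}.
\]
This gives, at the rescaled time $1/\Lambda$,
\[
\|\Pi h\|_Y\le C_\kappa\big(\|\theta_0\|_Y+E+\Lambda^{-1/2}N\big).
\]
We conclude by \eqref{iso2} in the rescaled variables. There $\gamma\le C_\Lambda(M+E)$ and $\|\theta\|_Y\le C_\Lambda N$, by \eqref{window}.
\end{proof}

\subsection{Closing the estimates}
Let $\Lambda\le T\le t^*$, and use the rescaled variables. Near the support of $\Pi$ the symbol $L$ is smooth uniformly in $\mu$, so $\|\Pi w_j\|_p\le C_\kappa\|\Pi\theta_j\|_p$. By \eqref{block}, \eqref{rem} and Gronwall's inequality,
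\[
\Big|\sup_{1/\Lambda\le t\le1}\|\Pi\theta_j(t)\|_p\Big|_Y\le C_\kappa\|\Pi\theta(1/\Lambda)\|_Y+\Err .
\]
On the other hand,
\[
(1-\Pi)\theta_j=-(1-\Pi)\Big(\mu+\frac{\eta^2}{|\xi|^2}\Big)w_j .
\]
Here $|\xi|\approx2^j$. Substituting $\eta=\kappa\eta'$, we see that on this region the multiplier has a kernel with $L^1$ norm at most $C(\mu+\kappa^2)$, where $C$ is independent of $\kappa$. Also $\mu\le1/\Lambda$. These two estimates bound $\Theta$, and Propositions \ref{maxreg} and \ref{cons} give
\begin{equation}\label{close}
N(T)\le C(\kappa^2+\Lambda^{-1})N+C_\kappa\big(\|\theta_0\|_Y+\Lambda^{-1/2}N\big)+\Err,\qquad\Lambda\le T\le t^*.
\end{equation}

For earlier times, let $A_Y(t)=|\sup_{[1,t]}\|\theta_j\|_p|_Y$ in the original variables. By \eqref{block} with $\mu=1$, Lemma \ref{comm} and \eqref{energy},
\[
A_Y(t)\le\|\theta_0\|_Y+C\int_1^t\big((1+A_\B)A_Y+E\big).
\]
So if $\epsilon$ is small in terms of $\Lambda$, the solution exists on $[1,\Lambda]$ and $A_Y(\Lambda)\le C_\Lambda(\|\theta_0\|_Y+E)$. For $T\le\Lambda$ the symbol $L$ is smooth, with bounds depending on $\Lambda$. Using \eqref{block} with $m=1$ and $m=L$ for the H\"older seminorms, we obtain
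\begin{equation}\label{early}
N(T)\le C_\Lambda(\|\theta_0\|_Y+E),\qquad2\le T\le\Lambda .
\end{equation}

Choose $\kappa$, then $\Lambda$, then $\ve$, and finally $\delta_0$, so that the total coefficient of $N$ in \eqref{close} is at most $\frac12$ when $M+E\le\delta_0$. Then \eqref{close} and \eqref{early} show that
\begin{equation}\label{boot}
M+E\le\delta_0\quad\Longrightarrow\quad N\le C(\|\theta_0\|_Y+E).
\end{equation}
Take $Y=\B$. Since the solution is smooth, $M$ is continuous in $t^*$, and $M\le C\epsilon$ at $t^*=\Lambda$. If $\epsilon_0$ is small, \eqref{boot} therefore gives $M\le C\epsilon$ throughout the life of the solution. By \eqref{point} the solution is global. Now \eqref{boot} holds for every admissible $Y$. With \eqref{symb} and \eqref{mono}, this is \eqref{mainest} for $H^\infty$ data.

\subsection{Rough data and uniqueness}\label{rough}
We return to the initial time $0$, and may assume that $\theta_0$ is not constant. If $\theta_0\in L^2$, let $\theta_0^n=\chi(2^{-n}|D|)\theta_0$. Otherwise $a$ is constant, and we let
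\[
\theta_0^n=\psi(4^{-n}X)\sum_{|j|\le n}\Delta_j\theta_0 ,
\]
where $\psi$ is a Schwartz function of the nonperiodic variables, with compact spectrum and $\psi(0)=1$. In both cases $\theta_0^n\in H^\infty$, $\|\theta_0^n\|_Y\lesssim\|\theta_0\|_Y$ for all $Y$ and large $n$, and $\nabla\theta_0^n\to\nabla\theta_0$ locally uniformly.

Following \cite{T}, introduce the summable frequency envelope
\[
c_j=\sum_i2^{-|i-j|/2}\,2^i\|\Delta_i\theta_0\|_\infty.
\]
Apply \eqref{mainest} with $p=q=\infty$ and $W_j=2^jc_0/c_j$. This gives
\begin{equation}\label{env}
2^j\big(\|\Delta^T_j\theta^n(t)\|_\infty+\|\Delta_j\theta^n(t)\|_\infty+\|\Delta_ju^n(t)\|_\infty\big)\le C(\theta_0)\,c_j
\end{equation}
for all $n$, $j$ and $t$.

If $\theta_0\in L^2$, any two solutions satisfy $\frac d{dt}\|\theta-\tilde\theta\|_2\le\|\nabla\tilde\rho\|_\infty\|\theta-\tilde\theta\|_2$. This gives convergence of the $\theta^n$, and uniqueness.

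If $\theta_0\notin L^2$, use \eqref{frame} and add constants to arrange that $u^n(t,0)=0$ and $\theta^n(t,0)=\theta_0(0)$. As $a$ is constant, no seminorm changes. The $\theta^n$ are locally Lipschitz in $(t,X)$, uniformly in $n$, so a subsequence converges locally uniformly. Each $\Delta_ju^n$ then converges locally uniformly, and by \eqref{env} so does $u^n$.

In both cases the limit solves \eqref{ipm}. It satisfies \eqref{env} and lies in $\B$, and it satisfies \eqref{mainest} by Fatou's lemma.

It remains to prove uniqueness when $a$ is constant and $\theta_0\notin L^2$. We use a Lagrangian div--curl formulation, in the spirit of \cite{FZ}. Let $\omega_2(f,r)$ be the second-order modulus of smoothness in $L^\infty$. By the classical characterization of $\dot B^1_{\infty,1}$ \cite[Chapter 2]{BCD}, a Lipschitz function $f$ lies in $\B$ exactly when
\[
\|f(\cdot+Z)-f\|_\infty=o(|Z|)\ \text{ as }|Z|\to\infty\qquad\text{and}\qquad\int_0^\infty\omega_2(f,r)\,\frac{dr}{r^2}<\infty,
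\]
and then the integral is comparable to $\|f\|_\B$. Moreover
\[
\omega_2(f\circ\Phi,r)\le\omega_2(f,\|\nabla\Phi\|_\infty r)+\|\nabla f\|_\infty\,\omega_2(\Phi,r).
\]
Let $\Phi_t=\mathrm{id}+\Xi$ be the flow of a solution, and let $U=u\circ\Phi=\partial_t\Xi$. By Gronwall's inequality, $U$ is bounded in $\B$ and $\|\Xi\|_\B=O(t)$ for small $t$. Pulling back $\curl(u+\theta e_d)=0$ and $\dv u=0$, we get
\begin{equation}\label{cauchy}
\begin{gathered}
\sum_idU^i\wedge d\Phi^i+d(\theta_0+a\Xi^d)\wedge d\Phi^d=0,\\
\sum_id\Phi^1\wedge\dots\wedge dU^i\wedge\dots\wedge d\Phi^d=0,
\end{gathered}
\end{equation}
where $dU^i$ stands in the $i$th place.

Closed forms $\phi=\sum_i\phi_i$, with the norm $\sum_i\|\phi_i\|_\infty$, form an algebra under $\wedge$. Indeed,
\[
\sum_j\|\Delta_j(\phi_i\wedge\phi'_k)\|_\infty\lesssim\|\phi_i\|_\infty\|\phi'_k\|_\infty .
\]
For $|i-k|\ge3$, only boundedly many $j$ contribute. Otherwise, write $\phi_i=d\tilde\phi$ with $\|\tilde\phi\|_\infty\lesssim2^{-i}\|\phi_i\|_\infty$. Then the product is $d(\tilde\phi\wedge\phi'_k)$, which gains a factor $2^{j-i}$ for $j\le i+5$.

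Now subtract \eqref{cauchy} for two solutions with the same datum, and estimate $U-\tilde U$ by its divergence and curl. For small $t$,
\[
\|U-\tilde U\|_\B\le Ct\|U-\tilde U\|_\B+C\|\Xi-\tilde\Xi\|_\B .
\]
Since $\Xi(t,0)=\tilde\Xi(t,0)=0$, Gronwall's inequality gives $\Xi=\tilde\Xi$ for a short time. The solutions therefore agree for that time, and we iterate. This completes the proof of Theorem \ref{main}.\qed

\section{Asymptotic stability on the whole space and in periodic domains}

\begin{proof}[Proof of Theorem \ref{asym}]
On $\R^d$, Bernstein's inequality reads
\[
\|\Delta_j^Tf\|_r\lesssim\big(T^{-\frac{d-1}2}2^{jd}\big)^{\frac1p-\frac1r}\|\Delta_j^Tf\|_p .
\]
With \eqref{mainest} and \eqref{mono} this gives the rates. If $\theta_0\in L^2$, then by \eqref{energy} and \eqref{env},
\[
\|\Delta_j^T\theta\|_\infty\le C(\theta_0)\min\big(T^{-\frac{d-1}4}2^{jd/2},\,2^{-j}c_j\big).
\]
So $\sum_j(1+2^j)\|\Delta_j^T\theta\|_\infty\to0$ by dominated convergence. This proves (1).

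In the periodic cases let a bar denote the horizontal mean. By incompressibility $\bar w$ depends only on $t$, so the frame in (2) exists. (For $L^2$ solutions $\bar w=0$ already.) The function $\theta-\bar\theta$ has spectrum in $\{|\xi|\ge1\}$, and hence
\[
\|\theta-\bar\theta\|_p\le2\sum_{2^{j+1}\ge\sqrt T}\|\Delta_j^T\theta\|_p\lesssim T^{-s/2}(\|\theta_0\|_Y+E).
\]
Let $h$ be given by \eqref{hdef}. The mean flux of $u$ through a level set equals $\bar w=0$, so $\bar h$ does not depend on $t$. The measure-preserving stratification is defined by $\rho^*(z+\bar h(z))=\Omega(z)$.

Let $\tilde h(t,z)$ be associated with $\bar\rho$ by \eqref{hdef}. The vertical derivatives of $\rho$, $\bar\rho$ and $\rho^*$ are all comparable to $-1$. Therefore
\[
\|\rho-\rho^*\|_p\lesssim\|h-\bar h\|_p\le2\|h-\tilde h\|_p\lesssim\|\theta-\bar\theta\|_p ,
\]
which gives the rate. The case $Y=\B$ shows that $\rho(t)\to\rho^*$ uniformly. By \eqref{env} the functions $\nabla\rho(t)$ have a common modulus of continuity, so they converge uniformly as well.
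\end{proof}

\section{Appendix: sharpness of the regularity assumption}

\begin{proof}[Proof of Theorem \ref{sharp}]
By embedding it suffices to treat $s=1+d/p$ and $q>1$. Let $\psi\in C_c^\infty(\R^d)$ equal $y$ on the unit ball, and put
\[
\theta_0=\frac{a(0)}n\sum_{i=n+1}^{2n}2^{-i}\psi(2^iX)+r^{3/2}\chi(4|X|/r),\qquad 0<r<4^{-n}.
\]
We have $2^{js}\|\Delta_j(2^{-i}\psi(2^i\cdot))\|_p\lesssim2^{-|i-j|}$. So the norm of $\theta_0$ in $L^2\cap B^s_{p,q}$ is $O(n^{1/q-1}+r^{1/2})$, which tends to $0$ as $n\to\infty$. On the sphere $|X|=r$ we have $\rho_0=\Omega(0)+O(r^2)$, whereas $\rho_0(0)=\Omega(0)+r^{3/2}$.

Suppose that the solution is global, and bounded in some $C^\alpha$. Let $Z_t=\Phi_t(0)$ and $O_t=\Phi_t(\{|X|<r\})$. Since $\rho$ is transported, there is $c>0$ such that for all $t$,
\begin{equation}\label{bubble}
\rho(t,Z_t)\ge\rho(t,Z)+c\qquad\text{for every }Z\in\partial O_t .
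\end{equation}
By \eqref{energy} there are $t_k\to\infty$ with $\|u(t_k)\|_2\to0$. Darcy's law gives $\nabla_x\theta=\partial_yv-\nabla_xw$. Hence any sequence of translates of $\theta(t_k)$ has a subsequence which converges locally uniformly to a function of $y$ alone.

If $\D\ne\R^d$, then $Z_t+2\pi e_1\notin O_t$, so the horizontal segment from $Z_t$ to this point meets $\partial O_t$. By \eqref{bubble}, $\theta(t)$ oscillates by at least $c$ on the segment. Translating by $Z_{t_k}$, we reach a contradiction.

If $\D=\R^d$, every such limit lies in $L^2$ and therefore vanishes. It follows that $\|\theta(t_k)\|_\infty\to0$. Take $Z\in\partial O_t$ directly below $Z_t$. Since $\Omega$ is decreasing, \eqref{bubble} gives $\theta(t,Z_t)-\theta(t,Z)\ge c$, which is again a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
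\bibitem{BMN} S. A. Banihashemi, S. Mohammadkhani and H. Q. Nguyen, Sharp stability and instability of stratified steady states for the incompressible porous media equation, arXiv:2609.37397.
\bibitem{BCM} R. Bianchini, D. C\'ordoba and L. Mart\'inez-Zoroa, Non existence and strong ill-posedness in $H^2$ for the stable IPM equation, arXiv:2410.01297.
\bibitem{BCP} R. Bianchini, T. Crin-Barat and M. Paicu, Relaxation approximation and asymptotic stability of stratified solutions to the IPM equation, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{BCSW} R. Bianchini, T. Crin-Barat, L.-Y. Shou and S. Wang, Sharp asymptotic stability of the IPM equation in $\R^2$ via isopycnal coordinates, arXiv:2611.06241.
\bibitem{BJPW} R. Bianchini, M. J. Jo, J. Park and S. Wang, Sharp asymptotic stability of the incompressible porous media equation, arXiv:2505.05165.
\bibitem{CCL} \'A. Castro, D. C\'ordoba and D. Lear, Global existence of quasi-stratified solutions for the confined IPM equation, \emph{Arch. Ration. Mech. Anal.} 232 (2019).
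\bibitem{E} T. M. Elgindi, On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 573--599; arXiv:1411.6958.
\bibitem{FZ} U. Frisch and V. Zheligovsky, A very smooth ride in a rough sea, \emph{Comm. Math. Phys.} 326 (2014).
\bibitem{JK} M. J. Jo and J. Kim, Quantitative asymptotic stability of the quasi-linearly stratified densities in the IPM equation with the sharp decay rates, arXiv:2210.11437.
\bibitem{KY} A. Kiselev and Y. Yao, Small scale formations in the incompressible porous media equation, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{LL} S. Li and Y. Li, Sharp asymptotic stability of the incompressible porous medium equation on the whole plane, arXiv:2611.14130.
\bibitem{Lu} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.
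\bibitem{P} J. Park, Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure, arXiv:2403.14187.
\bibitem{T} T. Tao, Global regularity of wave maps I. Small critical Sobolev norm in high dimension, \emph{Internat. Math. Res. Notices} (2001), no. 6.
\bibitem{XY} Y. Xie and H. Yu, Mild ill-posedness in $W^{1,\infty}$ for the incompressible porous media equation, arXiv:2410.23727.
\end{thebibliography}

\end{document}
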